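\documentclass[11pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\DeclareMathOperator{\dom}{dom}

\title{Topology of horocycles on geometrically infinite surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine, up to orbit equivalence, the possible closures of a horocycle on a surface of pinched negative curvature with arbitrary fundamental group. Apart from the two classical cases, they are exactly the orbit closures in the Vershik flows of weighted Bratteli diagrams, and all of them occur on a single hyperbolic surface. It follows that the exceptional minimal sets are precisely the nontrivial minimal flows on noncompact one-dimensional spaces. We also show that minimal sets take every Hausdorff dimension in $[1,3]$, and that every aperiodic ergodic automorphism is a return map of the horocyclic flow for some invariant Radon measure.
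\end{abstract}

Key words: horocyclic flow, geometrically infinite, orbit closures, minimal sets, Bratteli diagrams

\section{Introduction}

Let $M$ be a complete oriented surface whose curvature lies between two negative constants. Its fundamental group $\Gamma$ is assumed not to be cyclic, but it may be infinitely generated. We want to know which sets can arise as the closure of an orbit of the stable horocyclic flow $h_s$ on $T^1M$. Two flows are \emph{orbit equivalent} if some homeomorphism sends the oriented orbits of one to those of the other, and we answer the question up to this equivalence.

Denote by $X$ the universal cover of $M$, by $\Lambda\subset\partial X$ the limit set, and by $\Omega^+$ the set of vectors of $T^1M$ whose lifts point to $\Lambda$. If $\Gamma$ is finitely generated, a horocycle is either closed or dense in $\Omega^+$ \cite{Hed36,Dal00}. Burniol Clotet \cite{Bur23} extended this classification to nonpositive curvature, where a horocycle outside $\Omega^+$ may also accumulate on all of $\Omega^+$. He deduced that a minimal set is a closed horocycle or $\Omega^+$. We call any other minimal set \emph{exceptional}.

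For arbitrary $\Gamma$, the closure of a horocycle is $\Omega^+$ exactly when its center is a horocyclic limit point. The remaining horocycles are much less well understood. Kulikov \cite{Kul04} and Matsumoto \cite{Mat16} found surfaces with no minimal set. Farre, Landesberg and Minsky \cite{FLM23,FLM24} described all the closures in $\Z$-covers of closed hyperbolic surfaces. Dal'bo, Farre, Landesberg and Minsky \cite{DFLM25} then constructed the first exceptional minimal set, as well as closures of any Hausdorff dimension in $(1,2)$. To our knowledge, no description of all the possible closures has been proposed.

Our description is combinatorial. A \emph{diagram} $\cD$ is a directed graph with a countable set of vertices $V_0\sqcup V_1\sqcup\cdots$, where $V_0$ consists of one vertex, the root, and every edge goes from some $V_{k-1}$ to $V_k$. Each vertex other than the root receives a finite, nonempty, totally ordered set of edges. Each edge $e$ has a weight $w(e)\ge0$. The diagram is \emph{proper} if, for every $R$, each vertex emits only finitely many edges of weight at most $R$.

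Let $P$ be the space of infinite paths $x=(x_1,x_2,\dots)$ from the root, with the product topology, and put $W(x)=\sum_k w(x_k)\in[0,\infty]$. Two paths are \emph{cofinal} if they differ in finitely many edges, and they are then compared according to the last edge where they differ. Unless it is the largest of its class, a path $x$ has an immediate successor $\tau x$. We set
$$\Sigma_\cD=\{(x,t)\in P\times\R:\ t\ge W(x)\},\qquad \hat\tau(x,t)=(\tau x,\ t+W(\tau x)-W(x)).$$
If $\cD$ is proper, the sets $\{t\le R\}$ are compact in $\Sigma_\cD$. The \emph{Vershik flow} $Z_\cD$ is the suspension of the partially defined map $\hat\tau$ (see Section \ref{Sec:sections}).

\begin{theorem}\label{main}
Let $M$ be as above and let $v\in T^1M$.
\begin{enumerate}
\item If the end point of $v$ is horocyclic, then $\overline{h_\R v}=\Omega^+$.
\item Otherwise, either $h_\R v$ is periodic, or $\overline{h_\R v}$ is orbit equivalent to the closure of an orbit in the Vershik flow of a proper diagram.
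\end{enumerate}
\end{theorem}

Item 1 is classical (Theorem \ref{density}). The next result shows that the list in item 2 cannot be shortened. Recall that a hyperbolic surface is of the first kind if its limit set is the whole circle.

\begin{theorem}\label{universal}
There is a hyperbolic surface $M_u$ of the first kind with the following property. For every proper diagram $\cD$, the flow $Z_\cD$ is orbit equivalent to the horocyclic flow on a closed invariant subset of $T^1M_u$.
\end{theorem}

Thus every closure in item 2 that is not a periodic orbit, on any surface, already appears on $M_u$. For minimal sets the answer can be stated without diagrams. All flows below act on locally compact separable metrizable spaces, and \emph{one-dimensional} refers to topological dimension.

\begin{corollary}\label{minimal}
A flow is orbit equivalent to an exceptional minimal set of some surface $M$ if and only if it is minimal, is not reduced to one orbit, and acts on a noncompact one-dimensional space. All these flows occur in $T^1M_u$. More generally, so does every flow on a one-dimensional space which has no nonempty compact invariant subset.
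\end{corollary}

The construction behind Theorem \ref{universal} also gives the whole range of Hausdorff dimensions.

\begin{theorem}\label{dimension}
For every $d\in[1,3]$, there is a hyperbolic surface of the first kind with an exceptional minimal set of Hausdorff dimension $d$.
\end{theorem}

Finally, we consider ergodic $h_s$-invariant Radon measures $m$ on hyperbolic surfaces. The times $r$ for which the geodesic flow $g_r$ sends $m$ to a multiple of itself form a closed subgroup of $\R$. On a large class of surfaces, Sarig \cite{Sar10} proved that this subgroup is $\R$ unless $m$ is carried by one horocycle. In \cite{DFLM25} there is a conservative example where it is trivial. Item 2 below supplies the remaining subgroups.

\begin{theorem}\label{measures}
\begin{enumerate}
\item Let $T$ be an ergodic automorphism of a nonatomic standard probability space. Some minimal set in $T^1M_u$ carries a unique invariant Radon measure up to scaling, and has a compact cross-section whose return map is isomorphic to $T$ for the induced measure. Moreover, every metrizable Choquet simplex is a base of the cone of invariant Radon measures of some minimal set in $T^1M_u$.
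\item For every $\lambda>0$, some hyperbolic surface has an ergodic $h_s$-invariant Radon measure $m$ such that $(g_r)_*m$ is proportional to $m$ for $r\in\lambda\Z$ and singular to $m$ for all other $r$.
\end{enumerate}
\end{theorem}

In particular, a return map of the horocyclic flow can be a Bernoulli shift.

The idea of building a surface by prescribing the routes open to an efficient geodesic ray comes from \cite{DFLM25}, and our weights play the role of the slack in \cite{FLM24}. The coding by towers adapts the method of Vershik \cite{Ver81} and of Herman, Putnam and Skau \cite{HPS92}; see \cite{Dan01} for locally compact systems. Lindsey and Trevi\~no \cite{LT16} used Bratteli diagrams in a similar spirit to construct flat surfaces. We do not treat surfaces whose curvature may vanish.

\section{Preliminaries}

\subsection{Horocycles and heights}

Fix $o\in X$ and write $\beta_\xi(q,p)=\lim_{z\to\xi}(d(z,q)-d(z,p))$. The \emph{height} of a horocycle $H$ with center $\xi$ is $\beta_\xi(o,q)$, for any $q\in H$. It is the signed distance from $o$ to $H$, and it is positive when $o$ lies outside the horoball. Center and height identify the space of horocycles with $\cH=\partial X\times\R$. The map $g_r$ adds $r$ to the height, and it is an orbit equivalence of the horocyclic flow. The group acts by
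$$\gamma(\xi,t)=(\gamma\xi,\ t+c(\gamma,\xi)),\qquad c(\gamma,\xi)=\beta_\xi(\gamma^{-1}o,o).$$
Closed $h_s$-invariant subsets of $T^1M$ correspond to closed $\Gamma$-invariant subsets of $\cH$. A point $\xi$ is \emph{horocyclic} if $\inf_\gamma c(\gamma,\xi)=-\infty$.

\begin{theorem}\label{density}\cite{Ebe77,Dal99,Dal00}
The closure of $h_\R v$ equals $\Omega^+$ if and only if the end point of $v$ is horocyclic.
\end{theorem}

Let $H,H'$ be horocycles with distinct centers $\xi,\xi'$ and heights $t,t'$. The point where $H$ meets the geodesic joining $\xi$ to $\xi'$ lies inside the horoball of $H'$ at depth
\begin{equation}\label{overlap}
2\langle\xi,\xi'\rangle_o-t-t'.
\end{equation}
Here $\langle\xi,\xi'\rangle_o$ is the Gromov product, which tends to infinity as the angle at $o$ between $\xi$ and $\xi'$ tends to $0$.

In the hyperbolic plane $\Hy$, we identify $\partial\Hy$ with the set $\R/\pi\Z$ of lines in $\R^2$, and horocycles with nonzero vectors $\pm z\in\R^2$. The center is the line $\R z$, the height is $\log\|z\|^2$, and $\mathrm{PSL}_2(\R)$ acts linearly. The derivative of $\gamma$ on $\R/\pi\Z$ at $\R z$ is $\|z\|^2/\|\gamma z\|^2$.

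\subsection{Cross-sections}\label{Sec:sections}

A \emph{cross-section} of a flow $\phi_s$ on $Y$ is a closed set $\Sigma\subset Y$ such that $(z,s)\mapsto\phi_sz$ is a surjective local homeomorphism from $\Sigma\times\R$ to $Y$. Orbits are not required to come back to $\Sigma$.

The forward and backward return times $r^\pm:\Sigma\to(0,\infty]$ are continuous. Indeed, they are upper semicontinuous because the above map is open, and lower semicontinuous because $\Sigma$ is closed and the map is locally injective. The return map $T$ is therefore a homeomorphism between two open subsets of $\Sigma$. Closed invariant subsets of $Y$ correspond to closed subsets of $\Sigma$ invariant under $T^{\pm1}$. Likewise, invariant Radon measures on $Y$ correspond to $T$-invariant Radon measures on $\Sigma$.

The \emph{suspension} of $T$ is obtained from $\Sigma\times[-1,1]$ as follows. We glue $(z,1)$ to $(Tz,-1)$ whenever $Tz$ is defined, and we delete the points $(z,\pm1)$ which have not been glued. Its orbits are the resulting oriented curves.

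\begin{lemma}\label{suspension}
A flow with a cross-section is orbit equivalent to the suspension of its return map.
\end{lemma}

\begin{proof}
The closed set $\{(z,s)\in\Sigma\times\R:-r^-(z)/2\le s\le r^+(z)/2\}$ maps onto $Y$, and the only identifications are those of $(z,r^+(z)/2)$ with $(Tz,-r^-(Tz)/2)$. A compact subset of $Y$ lies in $\phi_{[-R,R]}K$ for some compact $K\subset\Sigma$. Since $|s|$ is the time to the nearest return, its preimage lies in the compact set $(\Sigma\cap\phi_{[-2R,2R]}K)\times[-R,R]$. So the map is proper, hence a quotient map. It remains to replace $s$ by $\arctan s/\arctan(r^\pm(z)/2)$, according to the sign of $s$.
\end{proof}

The following fact is standard; compare \cite{AM88}.

\begin{lemma}\label{zero_section}
A flow without fixed points on a one-dimensional space has a totally disconnected cross-section.
\end{lemma}

\begin{proof}
Each point has arbitrarily small neighborhoods $\phi_{[-\varepsilon,\varepsilon]}S$, with $S$ compact and the flow map injective on $S\times[-\varepsilon,\varepsilon]$ \cite{Whi33}. The product of a nontrivial continuum with an interval has dimension at least $2$, so $S$ is totally disconnected. After replacing $S$ by a small clopen subset, $\phi_{(-\varepsilon,\varepsilon)}S$ is open. Choose a locally finite sequence of such boxes whose interiors cover $Y$, with sections $S_i$.

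We make the $S_i$ disjoint, one at a time. A short orbit segment through a point of $S_i$ meets the previous sections finitely often. So we can cut $S_i$ into finitely many clopen pieces and push each of them slightly along the flow, off the previous sections. The union of the resulting sets is a cross-section.
\end{proof}

\subsection{Coding by diagrams}

A \emph{filtered space} is a metric space $B$ with a function $b:B\to[0,\infty)$ whose sublevel sets $B_n=\{b\le n\}$ are compact and totally disconnected. We give $B$ the topology in which a set is closed if its intersection with every $B_n$ is closed. The metric is continuous for this topology, and every compact set lies in some $B_n$. The function $b$ need not be continuous.

Two disjoint closed sets in $B$ are separated by a clopen set. To see this, separate them in $B_1$, extend the resulting partition to a clopen partition of $B_2$ which still separates them, and so on. As $B$ is $\sigma$-compact, it follows that every open cover is refined by a countable clopen partition.

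\begin{proposition}\label{coding}
Let $T$ be a homeomorphism between two open subsets of a filtered space $(B,b)$. Assume that $b\circ T-b$ is continuous, and that no point has all its forward iterates in a compact subset of $\dom T$. Put $\hat T(\xi,t)=(T\xi,t+b(T\xi)-b(\xi))$. Let $\Sigma\subset\{(\xi,t):t\ge b(\xi)\}$ be invariant under $\hat T^{\pm1}$, with compact sublevel sets $\{t\le n\}$. Then there is a proper diagram $\cD$ such that $(\Sigma,\hat T)$ is conjugate to the restriction of $\hat\tau$ to a closed invariant subset of $\Sigma_\cD$.
\end{proposition}

\begin{proof}
\textit{Step 1.} We construct clopen sets $\emptyset=D_0\subset D_1\subset\cdots$ with union $\dom T$, such that $TD_k$ is clopen and orbits stay in $D_k$ for a bounded number of consecutive steps.

Write $\dom T$ as a union of compact sets $K_1,K_2,\dots$. Suppose that orbits leave $D=D_{k-1}$ within $N$ steps, and let $K=K_k$. A forward orbit which starts in $K$ and remains in $D\cup K$ is contained in $K^0\cup\dots\cup K^N$, where $K^0=K$ and $K^{i+1}=TK^i\cap D$. This is a compact subset of $\dom T$, so there is no such orbit.

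Hence each $\xi\in K$ has an iterate $T^j\xi$ outside the closed set $D\cup K$. Choose a clopen neighborhood $N_\xi$ of $T^j\xi$ disjoint from $D\cup K$, and an open neighborhood $O_\xi$ of $\xi$ with $T^jO_\xi\subset N_\xi$. Finitely many of the $O_\xi$ cover $K$. Take a clopen set $U\supset K$, contained in their union and in $\dom T$, and disjoint from the corresponding $N_\xi$. We intersect $U$ with the preimage of a clopen neighborhood of $TK$ contained in the image of $T$, so that $TU$ is clopen too. Points of $U$ leave $D\cup U$ in bounded time, and points of $D$ leave $D$ in bounded time. So $D_k=D\cup U$ is as required.

\textit{Step 2.} We define towers. At level $0$ there is one tower, whose only floor is $B$. At level $k\ge1$, we partition the clopen set $B\setminus TD_k$ into countably many nonempty clopen sets $C$ with the following properties:
\begin{itemize}
\item the first time $q$ at which the orbit is outside $D_k$ is constant on $C$;
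\item each of $C,TC,\dots,T^qC$ has diameter at most $1/k$ and lies in one floor of level $k-1$;
\item each of the continuous functions $b\circ T^j-b$, $j\le q$, has oscillation at most $2^{-k}$ on $C$.
\end{itemize}
The sets $C,\dots,T^qC$ are the floors of a tower with base $C$. The floors of level $k$ form a clopen partition of $B$.

As $D_{k-1}\subset D_k$, a tower of level $k$ runs from bottom to top through a finite sequence of towers of level $k-1$. We take the towers as vertices, and these passages, in their order, as edges. Paths of length $k$ from the root then correspond to floors of level $k$, and the order on paths is the order on the floors of a tower.

The floors containing $\xi$ define a path $\kappa(\xi)$, and $\kappa:B\to P$ is continuous and injective. If $\xi\in\dom T$, then $\xi\in D_k$ for large $k$, and $\kappa(T\xi)=\tau\kappa(\xi)$. If not, $\xi$ is always on a top floor and $\kappa(\xi)$ has no successor. The same holds for $T^{-1}$.

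\textit{Step 3.} We choose the weights. Let $e$ be a passage through a tower of level $k-1$ with base $C$. It begins at a floor $C_e\subset C$ of level $k$, and we put
$$w(e)=\inf_{C_e}b-\inf_Cb\ge0.$$
A compact set meets only finitely many floors of level $k$, so the diagram is proper.

Let $b_k(\xi)$ be the infimum of $b$ on the floor of level $k$ containing $\xi$. The function $b_k$ is locally constant. It increases to $b$, because the diameters of the floors tend to $0$ and the sets $B_n$ are compact. If $e$ is the $k$th edge of $\kappa(\xi)$, the floors of levels $k-1$ and $k$ containing $\xi$ are $T^jC$ and $T^jC_e$ for some $j$. The bound on the oscillation gives
$$|b_k(\xi)-b_{k-1}(\xi)-w(e)|\le2^{1-k}.$$
Summing over $k$, we find that $\psi=b-W\circ\kappa$ is a uniform limit of locally constant functions, and is bounded. The map $(\xi,t)\mapsto(\kappa(\xi),t-\psi(\xi))$ sends $\Sigma$ into $\Sigma_\cD$ and intertwines $\hat T$ with $\hat\tau$. It is continuous, injective and proper, so it is a closed embedding.
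\end{proof}

\subsection{Enlarging a Fuchsian group}

The next lemma will be used to pass to surfaces of the first kind.

\begin{lemma}\label{enlarge}
Let $\Gamma$ be a torsion-free nonelementary Fuchsian group. Let $\cK$ be a nonempty $\Gamma$-invariant set of horocycles with centers in $\Lambda$ and heights at least $-1$. Then $\Gamma$ is contained in a torsion-free Fuchsian group $\Gamma'$ with limit set $\partial\Hy$ such that the sets $\gamma\Lambda$, $\gamma\Gamma\in\Gamma'/\Gamma$, are pairwise disjoint, and for every $R$ only finitely many of the sets $\gamma\cK$ contain a horocycle of height at most $R$.
\end{lemma}

\begin{proof}
Let $(O_j)_{j\ge1}$ be a basis of open arcs and $\Gamma_0=\Gamma$. Assume that $\Gamma_{j-1}$ has been constructed, with limit set $\Lambda_{j-1}$, and that heights in $\Gamma_{j-1}\cK$ are at least $-1$. If $O_j$ meets $\Lambda_{j-1}$, put $\Gamma_j=\Gamma_{j-1}$.

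Otherwise, choose a closed arc $J\subset O_j$ disjoint from its other $\Gamma_{j-1}$-translates. The function $\mu(\gamma)=\min_{\xi\in J}c(\gamma,\xi)$ tends to $+\infty$ on $\Gamma_{j-1}$. Fix $K\ge j+1-\min\mu$. Take a hyperbolic isometry $\delta$ with fixed points inside $J$ and translation length so large that $\delta^n\xi\in J$ and $c(\delta^n,\xi)\ge K|n|$ for all $n\ne0$ and $\xi\notin J$. By Klein's combination theorem, $\Gamma_j=\Gamma_{j-1}*\langle\delta\rangle$ is discrete.

Consider $\gamma=\gamma_0\delta^{n_1}\gamma_1\cdots\delta^{n_m}\gamma_m$ in normal form, with $m\ge1$. It sends $\Lambda_{j-1}$ into $\gamma_0J$, which is disjoint from $\Lambda_{j-1}$. It sends $\Gamma_{j-1}\cK$ to heights at least
$$-1+\sum_{i=1}^m\big(K|n_i|+\mu(\gamma_{i-1})\big)\ge j.$$
This quantity is below a given bound for only finitely many cosets $\gamma\Gamma_{j-1}$. By induction, the disjointness and finiteness statements hold for $\Gamma_j/\Gamma$.

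Let $\Gamma'=\bigcup\Gamma_j$. Elements outside $\Gamma_j$ send $\cK$ to heights greater than $j$. Hence both statements hold for $\Gamma'$, and $\Gamma'$ is discrete. Its limit set meets every $O_j$.
\end{proof}

\section{Proofs of the results}

\subsection{Closure of nondense horocycles}\label{Sec:structure}

Let $v\in T^1M$ be a vector whose horocycle is not periodic and whose end point is not horocyclic. Let $H_0=(\xi_0,t_0)$ be a lift of its horocycle, and let $\cO$ be the closure of $\Gamma H_0$ in $\cH$. Heights are bounded below on $\cO$. After replacing $v$ by some $g_rv$, we may assume that they are nonnegative, so that no open horoball of $\cO$ meets $\Gamma o$. Let $A$ be the set of centers of the horocycles of $\cO$, and put
$$b(\xi)=\min\{t:(\xi,t)\in\cO\},\qquad\xi\in A.$$
The sets $A_n=\{b\le n\}$ are compact, and $b(\gamma\xi)=b(\xi)+c(\gamma,\xi)$.

\begin{lemma}\label{unbounded}
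No horocycle of $\cO$ has bounded projection to $M$. The group $\Gamma$ acts freely on $A$, and the sets $A_n$ are totally disconnected.
\end{lemma}

\begin{proof}
A nontrivial element fixing a point of $A$ cannot change the heights of the horocycles centered there, because heights are bounded below. So it makes these horocycles periodic. In particular $\xi_0$ has trivial stabilizer, and freeness will follow from the first statement.

Suppose that $H\in\cO$ stays within distance $C$ of $\Gamma o$. Then no translate of $H$ enters a horoball of $\cO$ deeper than $C$. By (\ref{overlap}), if a translate of $H$ and a horocycle of $\cO$ both have height at most $R$, their centers are equal or at distance at least some $\varepsilon(R)>0$. As $H$ is a limit of translates of $H_0$, its center belongs to $\Gamma\xi_0$ and has trivial stabilizer. But $H$ passes within distance $C$ of infinitely many points $\gamma^{-1}o$. The corresponding horocycles $\gamma H$ have height at most $C$ and distinct centers, which is a contradiction.

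Finally, $A\subset\Gamma\xi_0\cup\Lambda$, so an arc contained in $A$ lies in $\Lambda$. It would then contain the fixed point of an axial isometry, contrary to freeness.
\end{proof}

Thus $(A,b)$ is a filtered space, and $\Gamma$ acts on it by homeomorphisms. For $\gamma\in\Gamma$ and $\xi\in\partial X$, consider the horocycle with center $\xi$ through $o$. Let $p(\gamma,\xi)$ be the signed length along it from $o$ to the geodesic which passes through $\gamma^{-1}o$ and ends at $\xi$. This is continuous in $\xi$. Bounds on $|p(\gamma,\xi)|$ and $|c(\gamma,\xi)|$ confine $\gamma^{-1}o$ to a compact set, independently of $\xi$, and so leave finitely many possibilities for $\gamma$.

\begin{lemma}\label{marker}
There is a clopen subset $B$ of the filtered space $A$ such that:
\begin{enumerate}
\item $B$ meets every $\Gamma$-orbit in $A$;
\item for every $n$, only finitely many $\gamma$ satisfy $\gamma\xi\in B$ and $|p(\gamma,\xi)|\le n$ for some $\xi\in A_n$;
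\item if $\gamma\xi,\gamma'\xi\in B$ and $\gamma\ne\gamma'$, then $p(\gamma,\xi)\ne p(\gamma',\xi)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $\varepsilon\in(0,1)$ smaller than $d(o,\gamma o)$ for every $\gamma\ne\mathrm{id}$. The set
$$Q=\{\xi\in A:\ c(\gamma,\xi)\ge-\varepsilon\text{ for all }\gamma\}$$
is closed. It meets every orbit, at any point where $b$ is within $\varepsilon$ of its infimum on the orbit. Define
\begin{align*}
F_0&=\{\gamma\xi:\ \xi\in A,\ p(\gamma,\xi)=0,\ c(\gamma,\xi)>0\},\\
F_j&=\{\gamma\xi:\ \xi\in A_j,\ |p(\gamma,\xi)|\le j,\ c(\gamma,\xi)\ge j+1\},\qquad j\ge1.
\end{align*}
In both cases $c(\gamma^{-1},\gamma\xi)=-c(\gamma,\xi)<-\varepsilon$, so $F=\bigcup_jF_j$ is disjoint from $Q$. If such a point $\gamma\xi$ lies in $A_m$, then $c(\gamma,\xi)\le m$. Only finitely many $j$ and $\gamma$ can therefore contribute to $F\cap A_m$, and $F$ is closed.

Let $B$ be a clopen set containing $Q$ and disjoint from $F$. Item 1 is clear. In item 2, we have $-n\le c(\gamma,\xi)<n+1$, because $b\ge0$ and $B\cap F_n=\emptyset$. In item 3, equality would put $\gamma^{-1}o$ and $\gamma'^{-1}o$ on one geodesic ending at $\xi$. If, say, $\gamma'^{-1}o$ is the farther from $\xi$, then $\gamma'\xi=(\gamma'\gamma^{-1})\gamma\xi\in F_0$.
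\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Theorem \ref{density}, it remains to treat a vector $v$ as above. The set $\Sigma=\{(\xi,t)\in\cO:\xi\in B\}$ is clopen in $\cO$ and meets every $\Gamma$-orbit. Let $V(\xi,t)$ be the image by $g_t$ of the vector at $o$ pointing to $\xi$. The map $(z,s)\mapsto h_sV(z)$ induces a surjective local homeomorphism from $\Sigma\times\R$ to $\overline{h_\R v}$.

The translates of $V(\Sigma)$ meet a horocycle $(\xi,t)\in\cO$ at the vectors $\gamma^{-1}V(\gamma(\xi,t))$ with $\gamma\xi\in B$, and these are ordered along it by $p(\gamma,\xi)$. By items 2 and 3 of Lemma \ref{marker}, the map from $\Sigma$ to $T^1M$ is proper and injective. Its image is therefore a cross-section of $\overline{h_\R v}$.

For $\xi\in B$, let $\gamma_\xi$ be the element with $\gamma_\xi\xi\in B$ for which $p(\gamma_\xi,\xi)$ is positive and smallest, when there is one. Put $T\xi=\gamma_\xi\xi$. Since $B$ is clopen, items 2 and 3 show that $\dom T$ is open and that $\gamma_\xi$ is locally constant on it. The same applies to $T^{-1}$. So $T$ is a homeomorphism between open subsets of $B$, and $b(T\xi)-b(\xi)=c(\gamma_\xi,\xi)$ is continuous. The return map to $\Sigma$ is $\hat T$.

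Suppose that the forward orbit of $\xi$ stays in a compact subset of $\dom T$. Then the forward orbit of $(\xi,b(\xi))$ stays in a compact subset of $\dom\hat T$, on which the return time is bounded. The corresponding half-horocycle is bounded in $T^1M$, and its accumulation set contains a bounded horocycle. This contradicts Lemma \ref{unbounded}.

By Proposition \ref{coding} and Lemma \ref{suspension}, $\overline{h_\R v}$ is orbit equivalent to a closed invariant subset of some $Z_\cD$. This subset has a dense orbit, as $\overline{h_\R v}$ does.
\end{proof}

\subsection{The surface of a diagram}\label{Sec:surface}

Let $\cD$ be a diagram, not necessarily proper. We write $\bar e$ for the edge $e$ run backwards, and put $\theta_k=10^{-2}e^{-k^2}$. To each vertex $v\in V_k$ we attach a copy $\Hy_v$ of the hyperbolic plane. We order the arcs of its boundary in the direction in which the negative end point of a vector moves under $h_s$. Then we choose:
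\begin{itemize}
\item disjoint open arcs $J_e\subset(-\theta_k,\theta_k)$ in $\partial\Hy_v$, one for each edge $e$ leaving $v$;
\item disjoint open arcs $J_{\bar e}\subset(\frac\pi2-\theta_k,\frac\pi2+\theta_k)$ in $\partial\Hy_v$, of a common radius $\sigma_v$, one for each edge $e$ entering $v$, placed in the order of these edges;
\item numbers $n(e)\ge10$, only finitely many of which lie below any given bound.
\end{itemize}
For $a=e$ or $\bar e$, let $\omega_a$ and $\rho_a$ be the center and the radius of $J_a$. Since a vertex receives finitely many edges, we can choose numbers $\ell_v$ level by level, starting with $0$ at the root, so that
\begin{equation}\label{levels}
\ell_v-\ell_u\ge n(e)-\log\sin\rho_e-\log\sin\sigma_v\qquad\text{for every edge }e:u\to v.
\end{equation}
Put $L_e=L_{\bar e}=\ell_v-\ell_u+w(e)$. If $R(\omega)$ denotes the rotation of angle $\omega$, we define
$$\gamma_a=R(\omega_a)\begin{pmatrix}e^{L_a/2}&0\\0&e^{-L_a/2}\end{pmatrix}R(\omega_{\bar a}+\tfrac\pi2)^{-1}.$$
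This is viewed as an isometry from the plane of the terminal vertex of $a$ to the plane of its initial vertex. We have $\gamma_{\bar a}=\gamma_a^{-1}$. If a unit vector $z$ makes an angle $\varphi$ with $\omega_{\bar a}$, then
\begin{equation}\label{norm}
\|\gamma_az\|^2=e^{L_a}\sin^2\varphi+e^{-L_a}\cos^2\varphi,
\end{equation}
and the angle $\varphi'$ between $\gamma_az$ and $\omega_a$ satisfies $|\tan\varphi\tan\varphi'|=e^{-L_a}$.

By (\ref{levels}), $e^{-L_a}\le e^{-10}\tan\rho_a\tan\rho_{\bar a}$. So there are closed arcs $I_a$, with center $\omega_a$ and radius at most $\rho_a/100$, such that $\gamma_a$ maps the complement of the interior of $I_{\bar a}$ onto $I_a$. We remove from each $\Hy_v$ the open half-planes bounded by its arcs $I_a$, and glue the resulting polygons by the maps $\gamma_a$. Distinct sides of a polygon are at distance at least $2$, so we obtain a complete hyperbolic surface $M_\cD$.

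For a path $\alpha=a_1\cdots a_m$, put $\gamma_\alpha=\gamma_{a_1}\cdots\gamma_{a_m}$. We identify the universal cover of $M_\cD$ with the plane of the root. The covering group $\Gamma$ then consists of the $\gamma_\alpha$ for loops $\alpha$ at the root.

A path is \emph{reduced} if no $a$ is followed by $\bar a$, and \emph{forward} if it contains no $\bar e$. An infinite reduced path determines nested arcs $\gamma_{a_1\cdots a_{k-1}}I_{a_k}$. Their diameters are $O(e^{-k})$, uniformly, because the geodesics joining their extremities are successively at distance at least $2$. The point of intersection is the \emph{end point} of the path. It depends continuously on the path, and distinct paths from one vertex have distinct end points.

Let $x=(x_{k+1},x_{k+2},\dots)$ be an infinite forward path from $u\in V_k$, with end point $\xi(x)\in\partial\Hy_u$. For $j>k$, let $z_j$ be a unit vector in the direction $\xi(x_{j+1},x_{j+2},\dots)$, and put
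$$\varepsilon_j(x)=\log\|\gamma_{x_j}z_j\|^2-L_{x_j},\qquad U(x)=\sum_{j>k}\varepsilon_j(x).$$
Here the angle in (\ref{norm}) is within $2\theta_j$ of $\pi/2$, so $-5\theta_j^2\le\varepsilon_j\le0$. Hence $U$ is continuous and $|U|\le1$. Let $H(x,t)$ be the horocycle of $\Hy_u$ with center $\xi(x)$ and height $t+U(x)-\ell_u$. For an edge $e$ entering $u$, the definitions give
\begin{equation}\label{equivariance}
\gamma_eH(x,t)=H(ex,\ t+w(e)).
\end{equation}

Call \emph{prefix} a finite reduced path $\alpha$ from the root which is empty or ends with a backward edge. Let $S_\alpha$ be the set of horocycles $\gamma_\alpha H(x,t)$, where $t\in\R$ and $x$ is an infinite forward path such that $\alpha x$ is reduced. By (\ref{equivariance}), $\Gamma S_\emptyset$ is the union of the sets $S_\alpha$. They are disjoint, since their centers are distinct.

For the same reason, an element $\gamma\in\Gamma$ sends $H(y,t')\in S_\emptyset$ to $H(x,t)\in S_\emptyset$ exactly when $x$ and $y$ agree after some level $k$ and
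\begin{equation}\label{tail}
\gamma=\gamma_{x_1\cdots x_k}\gamma_{y_1\cdots y_k}^{-1},\qquad t'=t+\sum_{j\le k}\big(w(y_j)-w(x_j)\big).
\end{equation}
The key estimate says that turning back is expensive. Write $n(\alpha)$ for the sum of the $n(e)$ over the backward edges $\bar e$ of $\alpha$, counted with multiplicity.

\begin{lemma}\label{cost}
The height of $\gamma_\alpha H(x,t)\in S_\alpha$ is at least $t-1+n(\alpha)$.
\end{lemma}

\begin{proof}
Let $\alpha=a_1\cdots a_m$ end at $u'$. The height of $H(x,t)$ is at least $t-1-\ell_{u'}$. We apply $\gamma_{a_m},\dots,\gamma_{a_1}$ in turn. By (\ref{norm}), the map $\gamma_{a_i}$ adds at least $L_{a_i}+\log\sin^2\varphi_i$ to the height, where $\varphi_i$ is the angle between $\omega_{\bar a_i}$ and the current center. This center lies outside $J_{\bar a_i}$, because $\alpha x$ is reduced.

The sum of the $L_{a_i}$ is at least $\ell_{u'}$, plus $2(\ell_v-\ell_u)$ for each backward edge $\bar e$ of $\alpha$, where $e:u\to v$. To this backward edge we charge the following losses $-\log\sin^2\varphi_i$:
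\begin{itemize}
\item its own, which is at most $-2\log\sin\rho_e$;
\item that of the preceding edge if it is forward, which is at most $-2\log\sin\sigma_v$;
\item those of the other edges in the forward run that precedes it, which add up to at most $\sum_j5\theta_j^2\le1$.
\end{itemize}
Every loss has been charged. By (\ref{levels}), each backward edge leaves a gain of at least $2n(e)-1\ge n(e)$.
\end{proof}

A subdiagram is \emph{hereditary} if, with each of its vertices, it contains all the edges entering that vertex and their initial vertices.

\begin{proposition}\label{realization}
Let $\cD'$ be a proper hereditary subdiagram of $\cD$. The set $\cO=\Gamma\{H(x,t):(x,t)\in\Sigma_{\cD'}\}$ is closed in $\cH$, and its heights are at least $-1$. The corresponding subset of $T^1M_\cD$ has a cross-section whose return map is conjugate to $\hat\tau$ on $\Sigma_{\cD'}$.
\end{proposition}

\begin{proof}
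By heredity and (\ref{equivariance}), $\cO\cap S_\alpha$ consists of the horocycles $\gamma_\alpha H(x,t)\in S_\alpha$ such that $x$ lies in $\cD'$ and $t$ is at least the total weight of $x$. In particular $t\ge0$, and Lemma \ref{cost} gives the lower bound on heights.

If such a horocycle has height at most $R$, then $t\le R+1$ and $n(\alpha)\le R+1$. The second bound leaves finitely many possible sequences of backward edges in $\alpha$. Only finitely many forward paths end at a given vertex, so there are finitely many possible $\alpha$. For each of them, the pairs $(x,t)$ with $t\le R+1$ form a compact set, because $\cD'$ is proper. Hence the sets $\cO\cap S_\alpha$ form a locally finite family of disjoint closed sets. It follows that $\cO$ is closed, and that $H$ is a homeomorphism from $\Sigma_{\cD'}$ onto a clopen subset of $\cO$ which meets every $\Gamma$-orbit.

Let $V(x,t)$ be the vector of $H(x,t)$ with negative end point $\pi/2$. The map $(z,s)\mapsto h_sV(z)$ induces a local homeomorphism from $\Sigma_{\cD'}\times\R$ onto the subset of $T^1M_\cD$ defined by $\cO$. The translates of $V(\Sigma_{\cD'})$ meet $H(x,t)$ at the vectors $\gamma V(y,t')$, with $y$ cofinal to $x$ and $\gamma,t'$ as in (\ref{tail}). The negative end point of such a vector is
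$$\gamma_{x_1\cdots x_k}(\eta),\qquad\eta=\gamma_{\bar y_k}\cdots\gamma_{\bar y_1}(\pi/2)\in I_{\bar y_k}.$$
All these maps preserve orientation, and the arcs $J_{\bar e}$ at a vertex are placed in the order of the edges. By induction on $k$, the points $\eta$ are distinct and are ordered first by $y_k$, then by $y_{k-1}$, and so on. The center $\xi(x_{k+1},x_{k+2},\dots)$ lies outside $(\frac\pi2-\theta_k,\frac\pi2+\theta_k)$. So the vectors $\gamma V(y,t')$ are distinct, and they appear along the horocycle in the order of the paths $y$. In particular, $V$ induces an injection of $\Sigma_{\cD'}$ into $T^1M_\cD$.

It remains to see that this injection is proper. Suppose that a sequence $\gamma_iV(z_i)$ converges. After applying a fixed element of $\Gamma$, and for large $i$, these vectors lie on horocycles $H(x^i,t^i)$, with $(x^i,t^i)$ converging in $\Sigma_{\cD'}$. Let $k_i$ be the last level at which $x^i$ and the path of $z_i$ differ, with $k_i=0$ if they are equal. If $k_i\ge1$, both end points of $\gamma_iV(z_i)$ lie in the $k_i$th nested arc of $x^i$, which has diameter $O(e^{-k_i})$. So $k_i$ is bounded. By (\ref{tail}), $\gamma_i$ takes finitely many values, and a subsequence of $z_i$ converges.

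We have obtained a cross-section, and by (\ref{tail}) its return map is $\hat\tau$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{universal}]
We define a diagram $\mathcal U$ by induction. A vertex of level $k$ consists of a positive integer label and a finite nonempty list $((u_1,w_1),\dots,(u_m,w_m))$, where the $u_i$ are vertices of level $k-1$ and the $w_i$ are nonnegative rationals. It receives, in this order, an edge of weight $w_i$ from each $u_i$. Every diagram with rational weights is a hereditary subdiagram of $\mathcal U$, as one sees by giving its vertices distinct labels.

In an arbitrary proper diagram, we may increase each weight of level $k$ by at most $2^{-k}$ to make it rational. This adds to $W$ a bounded continuous function $f$ on $P$, and $(x,t)\mapsto(x,t+f(x))$ conjugates the two maps $\hat\tau$. By Proposition \ref{realization} and Lemma \ref{suspension}, every $Z_\cD$ is therefore realized in $T^1M_{\mathcal U}$.

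Each vertex of $\mathcal U$ emits a pair of parallel edges. So each initial segment of a forward path from the root extends to a reduced loop, and the end points of infinite forward paths belong to $\Lambda$. Apply Lemma \ref{enlarge} to the union $\cK$ of all the sets $\cO$ of Proposition \ref{realization}, and let $M_u=\Hy/\Gamma'$. For each $\cO$, the sets $\gamma\cO$, $\gamma\Gamma\in\Gamma'/\Gamma$, are closed, disjoint and locally finite. Hence the covering $T^1M_{\mathcal U}\to T^1M_u$ restricts to a closed embedding on the set defined by $\cO$.
\end{proof}

\subsection{Minimal subsets of the horocyclic flow}

\begin{proof}[Proof of Corollary \ref{minimal}]
Let $\cM$ be an exceptional minimal set. It is the closure of any of its orbits, and Section \ref{Sec:structure} applies. By Lemma \ref{unbounded}, $\cM$ is not compact. If two horocycles of $\cO$ had the same center, the minimal sets $\cM$ and $g_r\cM$ would meet for some $r\ne0$. They would then coincide, and heights would not be bounded below. So each compact subset of the cross-section $\Sigma$ embeds in some $A_n$, and is totally disconnected. As $\cM$ is locally homeomorphic to $\Sigma\times\R$, it is one-dimensional.

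Conversely, consider a flow on a one-dimensional space with no nonempty compact invariant subset. It has no fixed points, so Lemma \ref{zero_section} provides a totally disconnected cross-section $B$, with return map $T$. Let $b:B\to[0,\infty)$ be continuous and proper. A forward orbit contained in a compact subset of $\dom T$ would give a bounded half-orbit of the flow, and thus a compact invariant set. We may therefore apply Proposition \ref{coding}, with $\Sigma$ the graph of $b$. By Lemma \ref{suspension} and Theorem \ref{universal}, the flow is orbit equivalent to a closed invariant subset of $T^1M_u$.

A minimal flow on a noncompact space has no nonempty compact invariant subset. If it is not a single orbit, its image in $T^1M_u$ is an exceptional minimal set, since $\Omega^+=T^1M_u$ has dimension $3$.
\end{proof}

\subsection{Hausdorff dimension}

\begin{proof}[Proof of Theorem \ref{dimension}]
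Write $d=1+\mu+\nu$, where either $\mu=0$ and $\nu\in[0,1]$, or $\mu\in[0,1]$ and $\nu=1$. Put $\delta_k=2^{-k/\nu}/k$ if $\nu>0$, and $\delta_k=0$ if $\nu=0$. The diagram has $N_k$ vertices of level $k$. Each vertex of level $k-1$ is joined to each vertex of level $k$ by two edges, of weights $0$ and $\delta_k$. We call the choice between these two edges the $k$th \emph{digit} of a path.

At level $k$ we take arcs of radii $\rho_k=\theta_{k-1}/(2N_k)$ and $\sigma_k=\theta_k/(2N_{k-1})$, and we set $n(e)=k+10$, $\ell_v=\ell_k$ and
$$N_k=\big\lfloor\exp\big(\mu(1-1/k)(\ell_k-\ell_{k-1})\big)\big\rfloor.$$
If $\ell_k$ is chosen large enough at each step, then (\ref{levels}) holds and $\ell_k\ge k\ell_{k-1}+k^3$.

The function $W$ is bounded and continuous on the Cantor set $P$, and every cofinality class is dense. So the graph of $W$ is a minimal closed invariant subset of $\Sigma_\cD$. By Proposition \ref{realization}, it defines an exceptional minimal set $\cM$. As in the proof of Theorem \ref{universal}, Lemma \ref{enlarge} transfers $\cM$ to a surface of the first kind. Its lift is a countable union of diffeomorphic images of $G\times\R$, where
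$$G=\{(\xi(x),W(x)+U(x)):x\in P\}.$$
We must show that $\dim_HG=\mu+\nu$.

We use two estimates. First, by (\ref{norm}), the derivative of $\gamma_{x_1\cdots x_k}$ on $(-\theta_k,\theta_k)$ is comparable to $e^{-\ell_k}$, uniformly in $x$ and $k$. Second, if $x$ and $y$ share their first $k$ edges, then
\begin{equation}\label{oscillation}
|U(x)-U(y)|\le5\theta_k.
\end{equation}
Indeed, for $j\le k$ the term $\varepsilon_j$ is a $1$-Lipschitz function of the direction of $z_j$, and the directions for $x$ and $y$ differ by at most $2^{j-k}\cdot2\theta_k$. The terms with $j>k$ contribute at most $\sum_{j>k}5\theta_j^2\le\theta_k$.

Let $m$ be the uniform measure on $P$. A cylinder of length $k$ has measure
$$m_k=\prod_{j\le k}(2N_j)^{-1}=e^{-(\mu+o(1))\ell_k}.$$

\textit{Upper bound.} The set $\xi(P)$ is covered by $1/m_k$ arcs of length $O(e^{-\ell_k})$. So $\dim_H\xi(P)\le\mu$ and $\dim_HG\le\mu+1$, which settles the case $\nu=1$. If $\mu=0$, then $N_k=1$. By (\ref{oscillation}), $G$ is then covered by $2^k$ sets of diameter $O(\delta_k+\theta_k)$, so $\dim_HG\le\nu$.

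\textit{Lower bound.} Consider a square of side $r$ in $\cH$, where $e^{-\ell_k}\le r\le e^{-\ell_{k-1}}$. If two paths first differ at level $j$, the distance between their end points is at least a constant times $\rho_je^{-\ell_{j-1}}$, and this quantity is at least $e^{-\ell_j}$ by (\ref{levels}). So the arc under the square meets the images of boundedly many cylinders of length $k-1$, and of $O(1+re^{\ell_{k-1}}/\rho_k)$ cylinders of length $k$. The latter have total measure
\begin{equation}\label{horizontal}
O\big(m_k+m_{k-1}\,r\,e^{\ell_{k-1}}/\theta_{k-1}\big)\le r^{\mu-o(1)},
\end{equation}
where we used $\mu\le1$ and $\log\theta_{k-1}=o(\ell_{k-1})$.

Suppose that $\nu>0$. We condition on one of these cylinders and on the whole sequence of vertices of the path. The digits after the $k$th are then independent and uniform. If two such paths first differ in the $i$th digit, with $i>k$ large, then by (\ref{oscillation}) their heights differ by at least
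$$\delta_i-\sum_{j>i}\delta_j-5\theta_{i-1}\ \ge\ \frac{\delta_i}{i+1}-5\theta_{i-1}\ \ge\ \frac{2^{-i/\nu}}{i^3}.$$
So the paths whose heights lie in an interval of length $r$ share their first $(\nu-o(1))\log_2(1/r)$ digits. Since $k=o(\log(1/r))$, their conditional probability is at most $r^{\nu-o(1)}$. This bound is trivial if $\nu=0$.

Together with (\ref{horizontal}), this shows that the image of $m$ on $G$ gives the square a mass at most $r^{\mu+\nu-o(1)}$. The mass distribution principle yields $\dim_HG\ge\mu+\nu$.
\end{proof}

\subsection{Invariant Radon measures}

\begin{proof}[Proof of Theorem \ref{measures}]
1. Let $T$ be a minimal homeomorphism of a Cantor set $B$, and restrict it to $B\setminus\{\xi_0\}$ for some point $\xi_0$. Every half-orbit of $T$ is dense. So the restriction satisfies the hypotheses of Proposition \ref{coding} with $b=0$ and $\Sigma=B\times\{0\}$, and all its orbits are dense. We obtain a minimal set in $T^1M_u$ with cross-section $B$. Its invariant Radon measures correspond to the finite measures on $B$ which are invariant under the restricted map. Such a measure has no atoms, because all orbits are infinite, so it is invariant under $T$.

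By the Jewett--Krieger theorem \cite{Jew70,Kri72}, every ergodic automorphism of a nonatomic standard probability space is isomorphic to a minimal uniquely ergodic homeomorphism of a Cantor set. By a theorem of Downarowicz \cite{Dow91}, every metrizable Choquet simplex is the set of invariant probability measures of a minimal homeomorphism of a Cantor set. This proves both statements.

2. Take the diagram with one vertex at each level, where consecutive vertices are joined by two edges of weights $0$ and $\lambda$. Construct $M_\cD$ with $n(e)=3k+10$ at level $k$. Let $\mathbb P$ be the product probability measure on $P$ which gives an edge $e$ probability proportional to $e^{-w(e)}$. Consider the measure
$$\mathbb P\otimes\sum_{t\in\lambda\Z}e^t\,\mathrm{Dirac}_t$$
on $P\times\R$, which we identify with $S_\emptyset$. It is preserved by the moves (\ref{tail}), so it extends uniquely to a $\Gamma$-invariant measure $\hat m$ on $\Gamma S_\emptyset$.

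We check that $\hat m$ is locally finite. By (\ref{equivariance}), the horocycles $\gamma_\alpha H(x,t)\in S_\alpha$ with a given $t\in\lambda\Z$ have total measure at most $e^t$. By Lemma \ref{cost}, the part of $S_\alpha$ of height at most $R$ therefore has measure $O(e^{R-n(\alpha)})$. A prefix is a succession of blocks, each made of a possibly empty forward run followed by one backward edge. Given its initial vertex, there are at most $2^{k+1}$ blocks whose backward edge has level $k$. Hence
$$\sum_\alpha e^{-n(\alpha)}\le\sum_{j\ge0}\Big(\sum_{k\ge1}2^{k+1}e^{-3k-10}\Big)^j<\infty.$$

Next, let $E\subset P\times\lambda\Z$ be a Borel set invariant under the moves (\ref{tail}). Each slice $E_t\subset P$ is invariant under finite permutations of the digits. So it has probability $0$ or $1$, by the Hewitt--Savage law. Changing the first digit shows that $E_t$ and $E_{t+\lambda}$ have the same probability. Thus $\hat m$ is ergodic.

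The product of $\hat m$ with arc length along horocycles descends to an ergodic $h_s$-invariant Radon measure $m$ on $T^1M_\cD$. The map $g_r$ replaces $t$ by $t+r$ and multiplies arc length by a constant. So it sends $m$ to a multiple of itself if $r\in\lambda\Z$. The moves (\ref{tail}) preserve $t$ modulo $\lambda$, so $(g_r)_*m$ is singular to $m$ for every other $r$.
\end{proof}

\end{document}
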